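\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dof}{dof}

\begin{document}

\title{Sufficient conditions for highly connected factors and Hamiltonian prisms in tough graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider three relatives of Chv\'atal's 1973 conjecture that every sufficiently tough graph is Hamiltonian. We show that, for each $k\geq 2$, every sufficiently tough graph has a $k$-connected spanning subgraph of maximum degree at most $k+1$. For $k\geq 4$ the subgraph can be made $k$-regular whenever parity permits; the same statement for $k=2$ is Chv\'atal's conjecture. The toughness we require depends only on $k$.

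The case $k=2$ of our first result settles a conjecture of Tk\'a\v{c} and Voss on trestles. We also prove the conjecture of Kaiser, Ryj\'a\v{c}ek, Kr\'al', Rosenfeld and Voss that the prism over every sufficiently tough graph is Hamiltonian. Our proofs use small seeds in the generic rigidity matroid.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph and let $c(G)$ denote its number of components. For a positive integer $t$, we say that $G$ is \emph{$t$-tough} if $|V|>t$ and
\[c(G-S)\leq\max\{1,|S|/t\}\qquad\text{for all }S\subseteq V.\]
(The requirement $|V|>t$ only excludes small complete graphs.) Chv\'atal~\cite{Ch} conjectured that there is a $t$ for which every $t$-tough graph is Hamiltonian. Bauer, Broersma and Veldman~\cite{BBV} showed that $t=2$ is not enough. We study three relatives of a Hamilton cycle.
\begin{itemize}
\item A \emph{$\Delta$-trestle} of $G$ is a $2$-connected spanning subgraph of maximum degree at most $\Delta$. The $2$-trestles are the Hamilton cycles.
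\item A \emph{$k$-factor} of $G$ is a $k$-regular spanning subgraph. The $2$-connected $2$-factors are the Hamilton cycles.
\item The \emph{prism} over $G$ consists of two copies of $G$, together with a \emph{vertical} edge joining the two copies of each vertex. It is Hamiltonian whenever $G$ has a Hamilton path.
\end{itemize}

If no connectivity is required, then factors are provided by a theorem of Enomoto, Jackson, Katerinis and Saito~\cite{EJKS}.

\begin{theorem}\label{thm:EJKS}
Every $k$-tough graph on $n$ vertices with $kn$ even has a $k$-factor.
\end{theorem}

Tk\'a\v{c} and Voss conjectured that, for each $\Delta\geq3$, every sufficiently tough graph has a $\Delta$-trestle; see~\cite{BBS}. The case $k=2$ of our first main result confirms this.

\begin{theorem}\label{thm:degree}
For every integer $k\geq2$ and every $\varepsilon>0$, there is an integer $t$ such that every $t$-tough graph on $n$ vertices has a $k$-connected spanning subgraph of maximum degree at most $k+1$, in which at most $\varepsilon n$ vertices have degree $k+1$.
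\end{theorem}

\noindent
The bound $k+1$ is best possible when $kn$ is odd. Our second main result shows that parity is the only obstruction once $k\geq4$.

\begin{theorem}\label{thm:regular}
For every integer $k\geq4$, there is an integer $t$ such that every $t$-tough graph on $n$ vertices with $kn$ even has a $k$-connected $k$-factor.
\end{theorem}

\noindent
We do not prove this for $k=2$, where it is Chv\'atal's conjecture, or for $k=3$; see Section~\ref{sec:conc}.

\subsection{Hamiltonian prisms}

Win~\cite{Win} proved that $1$-tough graphs have spanning trees of maximum degree at most three. Ellingham and Zha~\cite{EZ} proved that $4$-tough graphs have a \emph{$2$-walk}, that is, a spanning closed walk which visits each vertex at most twice. Having a Hamiltonian prism is a property strictly between having a $2$-walk and having a Hamilton path. Kaiser, Ryj\'a\v{c}ek, Kr\'al', Rosenfeld and Voss~\cite{KRKRV} conjectured that it, too, is forced by constant toughness. To our knowledge this has been verified only for special classes, such as $P_4$-free graphs~\cite{ESS}. We prove it in general.

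\begin{theorem}\label{thm:prism}
There is an integer $t$ such that the prism over every $t$-tough graph is Hamiltonian.
\end{theorem}

\subsection{Toughness and rigidity}

The earlier results closest to ours start with a factor and join up its components by adding few edges at each vertex. This is the approach of~\cite{EZ} and of Ellingham, Nam and Voss~\cite{ENV}, and it yields connected factors. Hasanvand~\cite{Has} showed that sufficiently tough graphs contain $m$ edge-disjoint spanning trees whose union has maximum degree at most $2m+1$.

We also extend a factor by a matching, but we must control vertex-connectivity. For this we use the rigidity matroid, as Garamv\"olgyi, Jord\'an, Kir\'aly and Vill\'anyi~\cite{GJKV} did for packing and orientation problems. A rigid graph has too many edges to be our subgraph. We therefore cut the graph into long paths and ask only that it become rigid when the paths are contracted.

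The edges which achieve this must form a matching. We find them by showing that deleting a set $S$ of vertices lowers the rank of the contracted graph by only a small fraction of $|S|$. This estimate comes from the \emph{matroid seeds} of Garamv\"olgyi, Jackson, Jord\'an and Vill\'anyi~\cite{GJJV}, which were introduced to study low rank matrix completion. Their idea is that a random sample of vertices extends to a small set outside which every vertex contributes the least possible amount to the rank. (A different use of vertex sampling, for almost Hamiltonicity, appears in~\cite{CHS}.)

\section{Terminology and preliminary results}

For $X\subseteq V$, let $N_G(X)$ be the set of vertices outside $X$ with a neighbour in $X$. A \emph{path factor} is a spanning subgraph whose components are paths. An \emph{$L$-partition} of $V$ is a partition into sets of size at least $L$ and less than $2L$. If all paths of a path factor have at least $L$ vertices, then we can cut them into subpaths which form an $L$-partition. Given a partition $\cP$ of $V$ and a set $M$ of edges, we write $M/\cP$ for the graph on $\cP$ in which two parts are adjacent if an edge of $M$ joins them.

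A $t$-tough graph has minimum degree at least $t$. The next lemma says that few vertices lose most of their neighbours when a set is deleted.

\begin{lemma}\label{lem:low}
Let $b$ be a positive integer, let $G$ be $t$-tough with $t\geq2b$, and let $S\subseteq V$. Then at most $2b|S|/t$ vertices have degree less than $b$ in $G-S$.
\end{lemma}
\begin{proof}
These vertices include an independent set $I$ which contains at least a fraction $1/b$ of them. The set $S'=S\cup N_G(I)$ has size at most $|S|+b|I|$, and the vertices of $I$ are isolated in $G-S'$. Hence $t|I|\leq|S'|$, by toughness if $|I|\geq2$ and by the minimum degree if $|I|=1$. This gives $|I|\leq2|S|/t$.
\end{proof}

Katerinis~\cite{Kat} proved a sharper and more general form of the following lemma. We include the short argument for the version we need.

\begin{lemma}\label{lem:f}
Let $G$ be $19$-tough and let $f:V\to\{1,2\}$ have even sum. Then $G$ has a spanning subgraph in which each vertex $v$ has degree $f(v)$.
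\end{lemma}
\begin{proof}
By Tutte's $f$-factor theorem (see~\cite{Sch}), it suffices to show that
\[\delta=f(S)+\sum_{v\in T}\big(\deg_{G-S}(v)-f(v)\big)-q\geq0\]
for all disjoint $S,T\subseteq V$. Here $q$ counts the components $C$ of $G-S-T$ for which $f(C)+e_G(C,T)$ is odd, and $\delta\equiv f(V)\pmod 2$. By Lemma~\ref{lem:low}, at most $6|S|/19$ vertices of $T$ have degree less than three in $G-S$. Each of these contributes at least $-2$ to the sum, and every other vertex of $T$ contributes at least $1$. Thus
\[\delta\geq|S|+|T|-\tfrac{18}{19}|S|-\max\{1,(|S|+|T|)/19\}\geq-1.\]
Since $\delta$ is even, $\delta\geq 0$.
\end{proof}

Let $Q$ be a graph and let $p:V(Q)\to\mathbb R^d$ be generic. Associate with each edge $uv$ the vector in $\mathbb R^{d|V(Q)|}$ which equals $p(u)-p(v)$ on the coordinates of $u$, equals $p(v)-p(u)$ on those of $v$, and is zero elsewhere. These vectors represent the \emph{rigidity matroid} $\cR_d(Q)$, whose rank we denote by $r_d(Q)$. If $Q$ has $N$ vertices, we put
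\[\dof(Q)=r_d(K_N)-r_d(Q),\]
and we call $Q$ \emph{$d$-rigid} if $\dof(Q)=0$. Two vertices $x,y$ are \emph{linked} in $Q$ if $r_d(Q+xy)=r_d(Q)$.

A \emph{$0$-extension} adds a new vertex joined to $d$ old vertices. A \emph{$1$-extension} deletes an edge $xy$ and adds a new vertex joined to $x$, $y$ and $d-1$ further old vertices. The following facts are standard; see~\cite{Wh}.

\begin{lemma}\label{lem:rig}
\begin{enumerate}[(a)]
\item We have $r_d(K_N)\leq dN$ for all $N$, and $r_d(K_N)=dN-\binom{d+1}2$ for $N\geq d$.
\item Both $0$-extensions and $1$-extensions preserve $\cR_d$-independence.
\item Every $d$-rigid graph on more than $d$ vertices is $d$-connected.
\end{enumerate}
\end{lemma}

We also use the Mendelsohn--Dulmage theorem~\cite{Sch}: if, in a bipartite graph, a set on one side is covered by some matching and a set on the other side is covered by some matching, then a single matching covers both. Finally, we use the Chernoff bound and the following form of the Local Lemma; see~\cite{AS}.

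\begin{lemma}\label{lem:LLL}
Consider finitely many events determined by independent random variables. Suppose that, for each event $A$, the probabilities of $A$ and of the events sharing a variable with $A$ sum to at most $1/4$. Then with positive probability none of the events occurs.
\end{lemma}

\section{Matroid seeds and rigid matchings}

Fix $d\geq1$. We call $Y\subseteq V(Q)$ a \emph{seed} of $Q$ if $\cR_d(Q)$ has a basis in which every vertex outside $Y$ has exactly $d$ neighbours, all of them in $Y$. This is a special case of the notion in~\cite{GJJV}, and our first lemma adapts the arguments of Section~3 of that paper.

\begin{lemma}\label{lem:seed}
\begin{enumerate}[(a)]
\item If every vertex outside $X\subseteq V(Q)$ has at least $d$ neighbours in $X$, then $X$ is contained in a seed of size at most $(2d+1)|X|$.
\item If $v$ lies outside some seed and has degree at least $d+1$, then $r_d(Q)=r_d(Q-v)+d$ and any two neighbours of $v$ are linked in $Q$.
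\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(a)} Choose $d$ edges to $X$ from each vertex outside $X$. By Lemma~\ref{lem:rig}, the chosen edges are independent and can be extended to a basis using at most $d|X|$ further edges. Adding the ends of these further edges to $X$ gives a seed.

\emph{(b)} Some basis has only $d$ edges at $v$, so $r_d(Q-v)\geq r_d(Q)-d$. A $0$-extension gives the reverse inequality. Suppose that neighbours $x,y$ of $v$ are not linked in $Q$. Then a basis of $Q-v$ together with $xy$ is independent. A $1$-extension turns this into an independent subgraph of $Q$ with $r_d(Q-v)+d+1$ edges, a contradiction.
\end{proof}

We next bound the rank of graphs which are tough up to an additive error. When $\alpha=0$, the lemma is a weak form of Vill\'anyi's theorem~\cite{Vil} that highly connected graphs are rigid, and the deletion of a simplicial vertex at the end of the proof follows his approach.

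\begin{lemma}\label{lem:rank}
There are integers $\kappa_d\geq d+1$ and $C_d$ with the following property. If $\alpha\geq0$ and the graph $Q$ satisfies
\begin{equation}\label{eq:tough}
c(Q-T)\leq\max\{1,\alpha+|T|/\kappa_d\}\qquad\text{for all }T\subseteq V(Q),
\end{equation}
then $\dof(Q)\leq C_d\,\alpha$.
\end{lemma}
\begin{proof}
Put $p=1/(8d+4)$ and choose an integer $b\geq d+1$ with $\mathbb P(\mathrm{Bin}(b,p)<d)\leq p$. Let $\kappa_d=2b$ and $C_d=2bd/p$. For a fixed $\alpha$, take a counterexample $Q$ with as few vertices as possible and, subject to this, as many edges as possible. Then all linked pairs of $Q$ are adjacent, and $Q$ is not complete. Writing $N=|V(Q)|$, we have $dN\geq\dof(Q)>C_d\alpha$.

If $N\leq b$, then deleting all vertices except two non-adjacent ones gives $2\leq\alpha+1/2$. Then $C_d\alpha\geq db\geq dN$, which is impossible. Hence $N>b$.

Let $X_0$ be the set of vertices of degree less than $b$, and let $I\subseteq X_0$ be an independent set with $|I|\geq|X_0|/b$. If $I\neq\varnothing$, then $Q-N_Q(I)$ has at least $\max\{2,|I|\}$ components, so \eqref{eq:tough} gives $|I|\leq\alpha+|I|/2$. Thus $|X_0|\leq2b\alpha<pN$.

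Sample each vertex independently with probability $p$. Let $X$ consist of $X_0$, the sampled vertices, and the vertices with fewer than $d$ sampled neighbours. The expected size of $X$ is at most $3pN$, so for some outcome $(2d+1)|X|\leq3N/4$. By Lemma~\ref{lem:seed}(a), some vertex $v$ lies outside a seed containing $X$. It has degree at least $b$. By Lemma~\ref{lem:seed}(b), its neighbours form a clique and $r_d(Q)=r_d(Q-v)+d$.

Since the neighbours of $v$ form a clique, $c(Q-v-T)\leq c(Q-T)$ for all $T\subseteq V(Q)-v$. Hence $Q-v$ satisfies \eqref{eq:tough}. By Lemma~\ref{lem:rig}(a), $\dof(Q-v)=\dof(Q)$. This contradicts the choice of $Q$.
\end{proof}

The next lemma converts such a rank estimate into a matching. Statements of this kind follow from a theorem of Aharoni and Berger~\cite{AB}. We give a direct proof using the alternating tree method of Haxell~\cite{Hax}.

\begin{lemma}\label{lem:pack}
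Consider a matroid on a finite set $\cE$ with rank function $r$. Suppose that each $x\in\cE$ is assigned a set $\sigma(x)\subseteq V$ of size one or two, and put $\cE_S=\{x\in\cE:\sigma(x)\cap S=\varnothing\}$. If $r(\cE_S)\geq r(\cE)-|S|/3$ for all $S\subseteq V$, then there is a basis whose elements have pairwise disjoint sets $\sigma(x)$.
\end{lemma}
\begin{proof}
Say that $x$ \emph{meets} $y$ if $\sigma(x)\cap\sigma(y)\neq\varnothing$, and call a set \emph{scattered} if no two of its elements meet. Suppose that no basis is scattered.

Consider a largest scattered independent set $I$ together with a sequence $x_1,\dots,x_j$ in $\cE$, where $j\geq 0$. Let $Y_i$ be the set of elements of $I$ which meet $x_i$. We call $(I;x_1,\dots,x_j)$ \emph{admissible} if $Y_1,\dots,Y_{j-1}$ are non-empty and, for each $i\leq j$,
\begin{enumerate}[(i)]
\item $x_i$ meets neither $x_l$ nor any element of $Y_l$, for all $l<i$, and
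\item $x_i$ is not spanned by $I-(Y_1\cup\dots\cup Y_{i-1})$.
\end{enumerate}
By (i), the sets $Y_i$ are disjoint and there are only finitely many admissible tuples. Choose one for which $(|Y_1|,\dots,|Y_j|,\infty)$ is lexicographically smallest.

Suppose first that every $Y_i$ is non-empty. Put $Y=\bigcup_iY_i$ and let $S$ be the union of the sets $\sigma(x)$ over $x\in Y\cup\{x_1,\dots,x_j\}$. Each $x_i$ meets an element of $Y_i$, so $|S|\leq 2|Y|+j\leq3|Y|$. Hence
\[r(\cE_S)\geq r(\cE)-|Y|>|I-Y|.\]
Thus some element of $\cE_S$ is not spanned by $I-Y$. Appending it gives an admissible tuple with a smaller vector, a contradiction.

It follows that $j\geq1$ and $Y_j=\varnothing$. Then $I+x_j$ is scattered and larger than $I$, so it contains a circuit. By (ii), this circuit intersects some $Y_i$. Take the least such $i$, choose $y\in Y_i$ in the circuit, and put $I'=I+x_j-y$. This is again a largest scattered independent set.

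For $l\leq i$, the sets $I-(Y_1\cup\dots\cup Y_{l-1})$ and $I'-(Y_1\cup\dots\cup Y_{l-1})$ have the same span, by the choice of $i$. Moreover, $x_j$ meets none of $x_1,\dots,x_i$. Hence $(I';x_1,\dots,x_i)$ is admissible, with sets $Y_1,\dots,Y_{i-1},Y_i-y$. Its vector is smaller, again a contradiction.
\end{proof}

We can now prove the lemma on which all three theorems rest. Put $L_d=36C_d$.

\begin{lemma}\label{lem:link}
Let $L\geq L_d$ and let $G=(V,E)$ be a $2\kappa_dL$-tough graph on $n$ vertices. Let $\cP_1,\cP_2$ be $L$-partitions of $V$. Let $A_1,\dots,A_q$ be subsets of $V$, not necessarily distinct, such that each $S\subseteq V$ contains at most $|S|/6$ of them. Then there are vertex-disjoint matchings $M_1,M_2\subseteq E$ and distinct vertices $y_i\in A_i$, $1\leq i\leq q$, such that
\begin{enumerate}[(a)]
\item $M_j/\cP_j$ is $d$-connected and $|M_j|\leq dn/L$, for $j=1,2$, and
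\item no $y_i$ is covered by $M_1\cup M_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cP\in\{\cP_1,\cP_2\}$, let $S\subseteq V$, and put $Q=E(G-S)/\cP$. The number $h$ of parts contained in $S$ is at most $|S|/L$. For $T\subseteq\cP$, toughness gives
\[c(Q-T)\leq h+c\Big(G-S-\bigcup T\Big)\leq h+\max\{1,\,|S|/L+|T|/\kappa_d\}.\]
Considering $h=0$ and $h\geq1$ separately, we see that \eqref{eq:tough} holds with $\alpha=3|S|/L$. By Lemma~\ref{lem:rank},
\begin{equation}\label{eq:dof}
\dof\big(E(G-S)/\cP\big)\leq 3C_d|S|/L\leq|S|/12.
\end{equation}

We form a direct sum of $q+2$ matroids. For $j=1,2$, take a copy of each edge $uv$ joining different parts of $\cP_j$, with $\sigma(uv)=\{u,v\}$. Represent it by the vector of the corresponding edge in the rigidity matroid of the complete graph on $\cP_j$. For each $i$, take a rank one uniform matroid on a copy of $A_i$, with $\sigma(y)=\{y\}$. Note that $A_i\neq\varnothing$, by the hypothesis for $S=\varnothing$.

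By \eqref{eq:dof} with $S=\varnothing$, both graphs $E/\cP_j$ are $d$-rigid. For general $S$, restricting the direct sum to $\cE_S$ lowers its rank by at most $2|S|/12+|S|/6=|S|/3$. Lemma~\ref{lem:pack} now gives vertex-disjoint matchings $M_1,M_2$ and distinct vertices $y_i$ satisfying (b). Each $M_j/\cP_j$ is $d$-rigid, and $|M_j|\leq d|\cP_j|\leq dn/L$. Since $|\cP_j|>n/(2L)>\kappa_d>d$, part (a) follows from Lemma~\ref{lem:rig}(c).
\end{proof}

\section{Path factors in subgraphs of large girth}

Lemma~\ref{lem:link} will rule out small separators with two large sides. To rule out the others, we work inside a subgraph of large girth. The sparsification in the next lemma is the one used by Alon~\cite{Al} in his work on linear arboricity.

\begin{lemma}\label{lem:host}
Given positive integers $g\geq3$, $m_0$ and $w_1,\dots,w_q$, there is an integer $D$ with the following property. Let $G$ be $D$-tough and let $H_0$ be a subgraph of $G$ of maximum degree at most three. Then there are a spanning subgraph $R$ of $G-E(H_0)$, a partition of $V$ into classes $U_1,\dots,U_q$, and a real number $m\geq m_0$, such that the following hold.
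\begin{enumerate}[(a)]
\item $R$ has maximum degree at most $D$ and girth greater than $g$, and the ends of each edge of $H_0$ are at distance at least $g$ in $R$.
\item If $X$ is a union of classes and $w(X)$ is the sum of the corresponding $w_i$, then every vertex has between $(w(X)-\frac14)m$ and $(w(X)+\frac14)m$ neighbours in $X$ in the graph $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D$ be large and even, and put $w=\sum_i w_i$ and $\eta=1/(16w)$. Below, $\gamma>0$ and the implied constants do not depend on $D$. Take a $D$-factor of $G$ by Theorem~\ref{thm:EJKS}, and remove the edges of $H_0$ to obtain $R_0$.

Assign each vertex independently to $U_i$ with probability $w_i/w$. For given $v$ and $i$, the number of $R_0$-neighbours of $v$ in $U_i$ lies outside $(1\pm\eta)Dw_i/w$ with probability at most $e^{-\gamma D}$. Each such event shares a variable with at most $qD^2$ events. By Lemma~\ref{lem:LLL}, we may fix a partition for which none occurs.

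Now form $R$ by keeping each edge of $R_0$ independently with probability $\pi=D^{-1+1/(2g)}$, and put $m=\pi D/w$. We wish to avoid two kinds of event.
\begin{itemize}
\item The number of $R$-neighbours of $v$ in $U_i$ lies outside $(1\pm4\eta)mw_i$. This has probability at most $e^{-\gamma m}$, and each edge affects two such events.
\item A given cycle of $R_0\cup H_0$, of length $\ell\leq g$ and with at most one edge in $H_0$, lies in $R\cup H_0$. An edge of $R_0$ lies in at most $D^{\ell-2}$ such cycles with no edge in $H_0$, each surviving with probability $\pi^\ell$. It lies in at most $3\ell D^{\ell-3}$ with one edge in $H_0$, each surviving with probability $\pi^{\ell-1}$.
\end{itemize}
Since $(\pi D)^g=D^{1/2}$, the events affected by any one edge have total probability $O(D^{-3/2})$. Each event depends on at most $D$ edges, so Lemma~\ref{lem:LLL} applies. An outcome which avoids all the events satisfies (a) and (b).
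\end{proof}

\begin{lemma}\label{lem:local}
Given integers $k\geq2$, $L\geq10$ and $g\geq3$, there is an integer $D$ with the following property. Let $G$ be $D$-tough and let $H_0$ be a subgraph of $G$ of maximum degree at most three. Then $G-E(H_0)$ has a spanning subgraph $R$ which satisfies Lemma~\ref{lem:host}(a), and $R$ has edge-disjoint spanning subgraphs $B$ and $F'$, such that the following hold.
\begin{enumerate}[(a)]
\item $B$ has maximum degree at most $k$ and contains a path factor $F$. The graph $F'$ is also a path factor. Every path of $F$ and of $F'$ has at least $L$ vertices.
\item Each vertex $v$ with $\deg_B(v)<k$ has a set $A_v$ of neighbours in $R-E(B\cup F')$, all of which have degree $k$ in $B$. If $\mathcal A$ is the family containing $k-\deg_B(v)$ copies of each $A_v$, then each $S\subseteq V$ contains at most $4k|S|/L$ members of $\mathcal A$.
\end{enumerate}
\end{lemma}
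\begin{proof}
Apply Lemma~\ref{lem:host} with $m_0=4(k+2)$ and with classes indexed by the triples $(i,a,s)\in\{1,\dots,L\}\times\{0,1\}\times\{0,1\}$. Give the class $(i,0,s)$ weight $L^2$ and the class $(i,1,s)$ weight $i$. Let $V_i$ be the union of the classes with first index $i$, let $Z$ be the union of those with second index $1$, and let $Y_s$ be the union of those with third index $s$.

Suppose that $X,Y$ are disjoint unions of classes with $w(X)<w(Y)$, and that we have deleted from $R$ the edges of a subgraph of maximum degree at most $k+2$. Each vertex of $X$ still has at least $(w(Y)-\frac12)m$ neighbours in $Y$, while each vertex of $Y$ has at most $(w(X)+\frac14)m$ neighbours in $X$. By Hall's theorem, $X$ can be matched into $Y$. We use this repeatedly, each time avoiding the edges already used.

We first construct a path factor. For $1\leq i<L$ we have
\[w(V_{i+1}-Z)<w(V_i)<w(V_{i+1}).\]
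By the Mendelsohn--Dulmage theorem, there is a matching between $V_i$ and $V_{i+1}$ which covers $V_i$ and $V_{i+1}-Z$. These matchings partition $V$ into paths, each of which starts in $V_1\cup Z$ and runs through consecutive sets $V_i$ to $V_L$.

Since $w(Z)=L(L+1)<w(V_1)$, we can match $Z-V_1$ into $V_1$. Use this matching to join each path which starts outside $V_1$ to the first vertex of its own path starting in $V_1$. The result is a path factor whose paths have at least $L$ vertices and have their ends in $V_1\cup V_L$. We perform this construction twice to obtain $F'$ and $F$.

Next, $w(Y_0-Z)<w(Y_1)$ and $w(Y_1-Z)<w(Y_0)$, so there is a matching which covers $V-Z$. Let $B$ be the union of $F$ and $k-2$ such matchings, chosen successively. Then (a) holds, and every vertex outside $W=V_1\cup V_L\cup Z$ has degree $k$ in $B$.

Let $A_v$ be the set of neighbours of $v$ in $R-E(B\cup F')$ which lie outside $W$. We have $w(V-W)=2(L-2)L^2$ and $w(W)=5L^2+L$. Hence $|A_v|\geq\frac32L^3m$, and each vertex lies in at most $6kL^2m$ members of $\mathcal A$. Double counting gives (b).
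\end{proof}

A \emph{$(d,L)$-frame} is a spanning subgraph which consists of disjoint paths, whose vertex sets form an $L$-partition $\cP$, together with a matching $M$ of edges between distinct paths such that $M/\cP$ is $d$-connected. A frame has maximum degree at most three. Lemma~\ref{lem:local}(a) and Lemma~\ref{lem:link} with $q=0$ give the following.

\begin{corollary}\label{cor:frame}
For each $d\geq1$, every sufficiently tough graph contains a $(d,L_d)$-frame.
\end{corollary}

\section{The proof of Theorem~\ref{thm:degree}}

Choose an integer $L\geq\max\{L_k,24k,6k/\varepsilon\}$ and put $g=2kL$. Let $G$ be sufficiently tough, and apply Lemma~\ref{lem:local} with $H_0$ empty. Cut $F$ into subpaths which form an $L$-partition $\cP$.

Apply Lemma~\ref{lem:link} with $d=k$, with $\cP_1=\cP_2=\cP$, and with the family $\mathcal A$. We obtain a matching $M$ such that $M/\cP$ is $k$-connected, and distinct representatives for the members of $\mathcal A$, none of which is covered by $M$. Let $B^+$ be obtained from $B$ by joining each $v$ to the representatives of the copies of $A_v$. Put $H=B^+\cup M$.

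The graph $B^+$ lies in $R$. The representatives have degree $k+1$ in $B^+$, and all other vertices have degree $k$. Hence $H$ has maximum degree at most $k+1$. The number of vertices of degree $k+1$ is at most $|\mathcal A|+2|M|\leq6kn/L\leq\varepsilon n$.

It remains to show that $H$ is $k$-connected. Suppose that $H-S$ is disconnected for some $S$ with $|S|<k$. Each part of $\cP$ induces a connected subgraph of $H$, and $M/\cP$ is $k$-connected. Thus all parts disjoint from $S$ lie in one component of $H-S$. Let $A$ be the vertex set of another component. Then $A\cup S$ is covered by fewer than $k$ parts, so
\begin{equation}\label{eq:small}
|A\cup S|<2kL=g.
\end{equation}
The edges of $B^+$ with an end in $A$ therefore form a forest. Each vertex of $A$ has degree at least $k\geq2$ in this forest. It follows that the forest has at least $k$ leaves, and that they all belong to $S$. This contradicts $|S|<k$. \qed

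\section{The proof of Theorem~\ref{thm:regular}}

We will construct a subgraph with degrees $k-2$ and $k-1$, and complete it to a $k$-factor using Lemma~\ref{lem:f}. Deleting the edges of such a subgraph may destroy toughness, and may even disconnect the graph. Our next lemma shows that this cannot happen if a frame is kept in reserve.

\begin{lemma}\label{lem:reserve}
For all positive integers $s,L,\Delta$, there is an integer $t$ with the following property. Let $G$ be $t$-tough, let $H$ be a $(4s,L)$-frame in $G$, and let $J$ be a graph on $V$ of maximum degree at most $\Delta$ which is edge-disjoint from $H$. Then $G-E(J)$ is $s$-tough.
\end{lemma}
\begin{proof}
Put $d=4s$, $b=2dL+\Delta$, $t=2bd$ and $G'=G-E(J)$. Suppose that $G'-S$ is disconnected. Call a component of $G'-S$ \emph{small} if it has fewer than $2dL$ vertices. The vertices of small components have degree less than $b$ in $G-S$. By Lemma~\ref{lem:low}, there are at most $|S|/d$ small components.

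Let $A$ be the vertex set of a component which is not small. A vertex in another component has at least $t-\Delta\geq2dL$ neighbours in $G'$, all outside $A$. Hence both $A$ and $V-A$ have at least $2dL$ vertices.

We claim that at least $d$ edges of $H$ leave $A$. This is clear if $d$ paths of the frame meet both $A$ and $V-A$. Otherwise each of $A$ and $V-A$ contains a whole path of the frame. The corresponding vertices of $M/\cP$ are joined by $d$ internally disjoint paths. These give $d$ edge-disjoint paths in $H$ from $A$ to $V-A$, proving the claim.

Every edge of $H$ leaving $A$ ends in $S$, and $H$ has maximum degree at most three. Thus at most $3|S|/d$ components are not small. In total, $c(G'-S)\leq4|S|/d=|S|/s$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:regular}.}
Put
\[d=4\max\{k,19\},\qquad L=\max\{L_d,24k\},\qquad g=2kL,\qquad s=2\kappa_dL.\]
Let $G$ be sufficiently tough in terms of $k$. By Corollary~\ref{cor:frame}, it contains a $(4s,L_{4s})$-frame $H_0$. Apply Lemma~\ref{lem:local} with $k-2$ in place of $k$, and with $L$, $g$ and $H_0$. We obtain $R$, $B$, $F$, $F'$ and $\mathcal A$. Cut $F$ and $F'$ into subpaths which form $L$-partitions $\cP$ and $\cP'$.

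Let $J$ be the graph on $V$ whose edges are the pairs at distance at least $2$ and less than $g$ in $R$. The maximum degree of $R\cup J$ is bounded in terms of $k$, and $R\cup J$ is edge-disjoint from $H_0$. By Lemma~\ref{lem:reserve}, the graph $G_1=G-E(R\cup J)$ is $s$-tough.

Apply Lemma~\ref{lem:link} to $G_1$, $\cP$, $\cP'$ and $\mathcal A$. We obtain vertex-disjoint matchings $M,M'$ in $G_1$ such that $M/\cP$ and $M'/\cP'$ are $d$-connected, and distinct representatives for $\mathcal A$ which they do not cover. Define $B^+\subseteq R$ as in the proof of Theorem~\ref{thm:degree}, and put $H=B^+\cup M$. Then $B^+$ has minimum degree at least $k-2$, and every vertex has degree $k-2$ or $k-1$ in $H$.

The subpaths of $F'$ together with $M'$ form a $(d,L)$-frame. This frame is edge-disjoint from $H\cup J$, since $F'\subseteq R-E(B^+)$, the matchings avoid $R\cup J$, and $M\cap M'=\varnothing$. By Lemma~\ref{lem:reserve}, the graph $G_2=G-E(H\cup J)$ is $19$-tough.

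The function $f(v)=k-\deg_H(v)$ takes values in $\{1,2\}$ and has even sum, because $kn$ is even. By Lemma~\ref{lem:f}, we can add edges of $G_2$ to $H$ to obtain a $k$-factor $H^*$. Every edge of $H^*$ either lies in $R$ or joins two vertices at distance at least $g$ in $R$.

Suppose that $H^*-S$ is disconnected for some $S$ with $|S|<k$. As before, $H^*-S$ has a component whose vertex set $A$ satisfies \eqref{eq:small}. Let $T$ be the forest formed by the edges of $H^*\cap R$ with an end in $A$. Each vertex of $A$ has degree at least $k-2\geq2$ in $T$. Hence every component of $T$ has at least $k-2$ leaves, all in $S$. Since $2(k-2)\geq k$, the forest $T$ is a single tree, and it contains $A$.

Choose $v\in A$ and let $a=\deg_T(v)$. The tree $T$ has at least $a$ leaves, all in $S$. The other $k-a$ neighbours of $v$ in $H^*$ are at distance at least $g$ from $v$ in $R$. By \eqref{eq:small} they do not lie in $T$, so they too belong to $S$. Thus $|S|\geq k$, a contradiction. \qed

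\section{The proof of Theorem~\ref{thm:prism}}

By Corollary~\ref{cor:frame}, we may assume that $G$ contains a $(7,L_7)$-frame, with partition $\cP$ and matching $M$. We will find a spanning cactus with even cycles inside the frame. The passage from such a cactus to a Hamilton cycle of the prism is well known, see~\cite{CKRR}, and we include it for completeness.

Colour each path of the frame properly with two colours, so that the set $M'$ of bichromatic edges of $M$ is as large as possible. Interchanging the colours on any set of paths does not enlarge $M'$. Hence $M'$ contains at least half of the edges of $M$ across each bipartition of $\cP$. The multigraph obtained by contracting the paths and keeping the edges of $M'$ is therefore $4$-edge-connected.

By the theorem of Tutte and Nash-Williams (see~\cite{Sch}), this multigraph has two edge-disjoint spanning trees $T_1,T_2$. Following Jaeger~\cite{Jae}, add to $T_1$ a subforest of $T_2$ which has the same odd-degree vertices as $T_1$. We obtain $M''\subseteq M'$ such that $M''/\cP$ is connected and $M''$ covers an even number of vertices of each path.

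On each path, list the vertices covered by $M''$ in order as $a_1,\dots,a_{2r}$, and select the subpaths from $a_{2i-1}$ to $a_{2i}$ for $1\leq i\leq r$. The selected subpaths together with $M''$ form a non-empty family of vertex-disjoint cycles. These cycles are properly coloured, so they are even. Let $E_0$ be the set of unselected edges of the paths. A vertex on a cycle is incident with at most one edge of $E_0$, and any other vertex with at most two.

Call each of these cycles, and each vertex not on a cycle, a \emph{unit}. The paths together with $M''$ form a connected spanning subgraph of $G$. Hence we can choose $E_1\subseteq E_0$ which forms a spanning tree on the set of units.

The prism over an even cycle has a Hamilton cycle which uses every vertical edge and alternates between the two layers. Take such a cycle for each unit which is a cycle. For each unit which is a single vertex, take two parallel copies of its vertical edge, regarded as a cycle of length two. These cycles partition the vertices of the prism.

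Now process the edges $uv\in E_1$ one at a time. Delete one copy of the vertical edge at $u$ and one at $v$, and insert both copies of $uv$. The required vertical edges are available, by the bounds on the degrees in $E_0$. Since $E_1$ is a tree on the units, each step merges two different cycles, and we finish with a single spanning cycle. Each single-vertex unit is incident with an edge of $E_1$, so no doubled edge remains. We have found a Hamilton cycle of the prism over $G$. \qed

\section{Concluding remarks}\label{sec:conc}

\subsection{Cubic factors}

In the proof of Theorem~\ref{thm:regular}, the subgraph $H$ is connected and still leaves room for one more edge at every vertex. For $k=3$ this would force $H$ to be a Hamilton path or cycle, so a new idea is needed. We nevertheless expect the following to hold.

\begin{conjecture}
Every sufficiently tough graph of even order has a $3$-connected $3$-factor.
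\end{conjecture}

\subsection{The required toughness}

We have not tried to optimise our constants, and they are very large. The girth condition in Lemma~\ref{lem:host} alone makes the bound in Theorem~\ref{thm:degree} at least exponential in $k$. It would be interesting to know whether toughness linear in $k$ suffices in Theorem~\ref{thm:regular}, as it does in Theorem~\ref{thm:EJKS}.

\end{document}
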